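\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\m}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\partial\Omega}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Err}{Err}

\begin{document}

\title[Weyl's conjecture on NTA domains]{Weyl's conjecture for the Neumann Laplacian on non-tangentially accessible domains}
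\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Neumann eigenvalues of a bounded non-tangentially accessible domain in $\R^d$, for instance a quasidisk. We prove that the remainder in Weyl's law is $O(\lambda^{d-1})$ if and only if the boundary has finite area. In that case Weyl's conjectured two-term formula holds, provided that the periodic billiard trajectories form a null set. The boundary need not be locally a graph, and need not be Ahlfors regular.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Frank and Larson \cite{FL} recently obtained two-term asymptotics for averages of the eigenvalue counting function of a Lipschitz domain. Here we treat the Neumann counting function itself, on a much larger class of domains. Within this class we determine exactly when the remainder has the order predicted by Weyl, and we then identify the second term. We begin with the history of the problem.

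Let $\Omega\subset\R^d$, $d\ge2$, be a bounded domain, and let $\sigma$ be the restriction of $\mathcal H^{d-1}$ to $\bd$. Let $H$ be the Neumann Laplacian, defined by the form $\int_\Omega|\nabla u|^2$ on $H^1(\Omega)$. Let $N(\lambda)$ be the number of its eigenvalues that are at most $\lambda^2$. With $\omega_k$ the volume of the unit ball of $\R^k$, set
\[
c_0=(2\pi)^{-d}\omega_d,\qquad c_1=\tfrac14(2\pi)^{1-d}\omega_{d-1}.
\]
Weyl \cite{We} conjectured that
\begin{equation}\label{weyl}
N(\lambda)=c_0|\Omega|\lambda^d+c_1\sigma(\bd)\lambda^{d-1}+o(\lambda^{d-1}).
\end{equation}
For smooth domains, the bound $O(\lambda^{d-1})$ for the remainder goes back to Seeley \cite{Se}. Ivrii \cite{I1} proved \eqref{weyl} for such domains when the periodic billiard trajectories have measure zero. See \cite{Va,SV} for piecewise smooth domains, and \cite{BI,I2} for a reduction of the smoothness to a $C^1$-Dini condition. On rougher domains, bracketing loses a logarithm in the remainder \cite{Co,La,NS}. For Lipschitz domains, Brown \cite{Br} found the second term of the heat trace, and the following is known.

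\begin{thm}[\cite{FL}, Theorem 1.1]
If $\Omega$ is a bounded Lipschitz domain, then \eqref{weyl} holds in the sense of Riesz means of every order $\gamma>0$.
\end{thm}

These results all use a description of the boundary by graphs or smooth pieces. We only assume the following conditions of Jerison and Kenig \cite{JK}. Write $\delta(X)=\dist(X,\bd)$.

\begin{defn}[NTA domains]
A bounded domain $\Omega$ is non-tangentially accessible (NTA) if there is $C_0$ with these two properties.
\begin{enumerate}
\item Any $X,X'\in\Omega$ are joined in $\Omega$ by a curve of length at most $C_0|X-X'|$, each point $Z$ of which cuts off a subarc of length at most $C_0\delta(Z)$.
\item For $x\in\bd$ and $r\le\diam\Omega$, both $B(x,r)\cap\Omega$ and $B(x,r)\setminus\overline\Omega$ contain a ball of radius $r/C_0$. We call these the corkscrew balls.
\end{enumerate}
\end{defn}

The simply connected NTA domains of the plane are the quasidisks. If $\sigma(\bd)<\infty$, an inner normal $\nu$ exists almost everywhere. Let $\Sp$ be the unit sphere, with its surface measure $d\xi$, and put
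\[
\Sigma=\{(x,\xi)\in\bd\times\Sp:\xi\cdot\nu(x)>0\},\qquad d\varsigma=(\xi\cdot\nu)\,d\sigma\,d\xi .
\]
The billiard map is defined $\varsigma$-almost everywhere on $\Sigma$ (see Section \ref{s2}). Let $p(x,\xi)$ be the least period of $(x,\xi)$ under this map, with $p=\infty$ at non-periodic points. Here is our main result.

\begin{thm}\label{main}
Let $\Omega\subset\R^d$ be a bounded NTA domain.
\begin{enumerate}
\item $N(\lambda)=c_0|\Omega|\lambda^d+O(\lambda^{d-1})$ if and only if $\sigma(\bd)<\infty$.
\item If $\sigma(\bd)<\infty$ and $p=\infty$ almost everywhere, then \eqref{weyl} holds.
\item Whether $\sigma(\bd)$ is finite or infinite,
\[
\lim_{t\to0}4(4\pi t)^{(d-1)/2}\Big(\tr e^{-tH}-(4\pi t)^{-d/2}|\Omega|\Big)=\sigma(\bd).
\]
\end{enumerate}
\end{thm}

Part (2) is a case of the next theorem, which needs no dynamical hypothesis.

\begin{thm}\label{main2}
If $\Omega$ is a bounded NTA domain with $\sigma(\bd)<\infty$, then
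\[
\limsup_{\lambda\to\infty}\Big|\frac{N(\lambda)-c_0|\Omega|\lambda^d}{\lambda^{d-1}}-c_1\sigma(\bd)\Big|
\le\frac{(2\pi)^{1-d}}2\int_\Sigma\frac{d\varsigma}{p}\le\frac23\,c_1\sigma(\bd).
\]
\end{thm}

\begin{cor}\label{cor}
For such a domain, P\'olya's inequality $N(\lambda)\ge c_0|\Omega|\lambda^d$ holds for all large $\lambda$. If countably many hyperplanes cover $\sigma$-almost all of $\bd$, then \eqref{weyl} holds.
\end{cor}

For an example, choose disjoint intervals of lengths $2^{-n-2}$, $n\ge1$, in the middle of one side of the unit square. Replace the $n$-th interval by the $n$-th polygonal approximation of the von Koch arc. This gives a quasidisk of finite perimeter whose boundary is not Ahlfors regular, and \eqref{weyl} holds for it.

By part (1) of Theorem \ref{main}, the assumption of finite area cannot be weakened. We do not prove that the periodic set is always null. For smooth domains that is Ivrii's conjecture; see \cite{Pl} for recent work in the plane. See also \cite{Wa} for P\'olya's inequality at all energies on simply connected planar Lipschitz domains. Neither of these papers is used below.

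The proof has to overcome two difficulties. The first is that the errors made at the dyadic distances from the boundary must be summable. We propagate each wave packet in just one direction of time, a device that comes from \cite{Se,I1}. The exterior corkscrews let us charge the resulting error to short chords of $\Omega$, which Santal\'o's formula counts. The second difficulty is that waves may be trapped near a rough Neumann boundary, and the Rellich identity has no sign that would control them. The key lemma (Lemma \ref{key}) shows that the trapped waves span a subspace of small relative dimension. Its proof compares two perturbations of $H$ through the Birman--Schwinger principle. On the remaining subspace, a translation by one wavelength yields the law of reflection.

Some other ideas are borrowed. Comparison with a half-space at almost every boundary point is the basis of \cite{Br}. Semiclassical measures at a boundary were studied in \cite{GL}, and the contribution of periodic orbits to the second term is described for smooth domains in \cite{SV}. The necessity of finite area comes from the defect in Kr\"oger's inequality \cite{Kr}.

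Section \ref{s2} gathers facts about NTA domains. In Section \ref{s3} we compare $H$ with the Laplacians of the whole space and of a half-space. Section \ref{s4} contains the key lemma and the law of reflection. In Section \ref{s5} we prove the theorems, and then a local regularity estimate stated in Section \ref{s2}.

\section{Preliminaries}\label{s2}

Throughout, $\Omega$ is a bounded NTA domain, and constants may depend on it. We assume that $\sigma(\bd)<\infty$, except in Section \ref{s52}.

\begin{lem}\label{geo}
The reduced boundary $\partial^*\Omega$ has full $\sigma$-measure, and $\sigma(B(x,r))\gtrsim r^{d-1}$ for $x\in\bd$ and $r\le\diam\Omega$. Let $x\in\partial^*\Omega$ and $\Pi_x=\{y:y\cdot\nu(x)>0\}$. As $r\to0$:
\begin{enumerate}
\item $(\Omega-x)/r\to\Pi_x$ in $L^1_{loc}$;
\item $r^{1-d}\sigma(x+r\,\cdot)$ tends weakly to the surface measure of $\partial\Pi_x$;
\item each compact subset of $\Pi_x$ eventually lies in $(\Omega-x)/r$, and each compact subset of $-\Pi_x$ eventually lies outside its closure.
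\end{enumerate}
\end{lem}

\begin{proof}
By the corkscrew condition, $\bd$ is the measure-theoretic boundary of $\Omega$. Everything except (3) then follows from Federer's criterion, De Giorgi's structure theorem and the relative isoperimetric inequality \cite[Chapter 5]{EG}. If the rescaled boundaries accumulated at a point outside $\partial\Pi_x$, the two corkscrew balls near that point would contradict (1). This gives (3).
\end{proof}

Let $\X=\Omega\times\Sp$, with points $z=(X,\xi)$ and measure $dz=dX\,d\xi$. Let $\ell(z)$ be the length of the chord through $z$, that is, of the component of $\Omega\cap(X+\R\xi)$ that contains $X$. Apply the area formula to the projection of $\bd$ along $\xi$. It shows that almost every line parallel to $\xi$ meets $\bd$ in finitely many points, all in $\partial^*\Omega$ and with $\xi\cdot\nu\ne0$. By Lemma \ref{geo}, the line enters or leaves $\Omega$ at each of them. The area formula also gives Santal\'o's formula \cite{Sa}
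\begin{equation}\label{santalo}
\int_\X f\,dz=\int_\Sigma\int_0^{\ell}f(x+t\xi,\xi)\,dt\,d\varsigma,
\qquad
\int_\X\frac{dz}{\ell}=\varsigma(\Sigma)=\omega_{d-1}\sigma(\bd).
\end{equation}
For the same reason the billiard map, which follows a chord and then reflects $\xi$, is almost everywhere defined and invertible, and preserves $\varsigma$. By Poincar\'e recurrence, almost every orbit has finitely many reflections in bounded time. So the billiard flow $\Phi_t$ is defined almost everywhere on $\X$ and preserves $dz$.

Let $T(z)\in(0,\infty]$ be the least period of $z$ under the flow. Averaging $\ell$ over each periodic orbit gives
\begin{equation}\label{period}
\int_\X\frac{dz}{T(z)}=\int_\Sigma\frac{d\varsigma}{p}.
\end{equation}
The value $p=1$ is impossible, and $p=2$ forces $\xi=\nu(x)$. Hence $p\ge3$ almost everywhere, which proves the second inequality in Theorem \ref{main2}.

We use Jones's linear extension operator $\E$ \cite{Jo}. On a small Whitney cube of the exterior, $\E u$ is built from averages of $u$ over nearby interior cubes of comparable size. Jones's estimates are therefore local. There is $A\ge2$ such that, for small balls $B$ centered on $\bd$ and $1\le q<\infty$,
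\begin{equation}\label{jones}
\|\E u\|_{L^q(B)}\lesssim\|u\|_{L^q(AB\cap\Omega)},\qquad
\|\nabla\E u\|_{L^q(B)}\lesssim\|\nabla u\|_{L^q(AB\cap\Omega)}.
\end{equation}
As on any bounded extension domain, $H$ has compact resolvent, and its heat kernel satisfies \cite[Theorem 2.4.4]{Da}
\begin{equation}\label{heat}
0\le e^{-tH}(X,X')\le Ct^{-d/2},\qquad 0<t\le1.
\end{equation}
If $V$ is real and bounded, the kernel of $e^{-t(H+V)}$ lies between $e^{-t\|V\|_\infty}$ and $e^{t\|V\|_\infty}$ times that of $e^{-tH}$.

The following Meyers-type estimate is proved in Section \ref{s53}. For a ball $B$ of radius $r$, put $[u]_B^2=\sum_{k=0}^2\|r^{2k}H^ku\|_{L^2(B\cap\Omega)}^2$.

\begin{lem}\label{meyers}
After increasing $A$, there is $q>2$ such that, for $u$ in the domain of $H^2$ and small balls $B$ of radius $r$ centered on $\bd$,
\[
\|\E u\|_{L^q(B)}+r\|\nabla\E u\|_{L^q(B)}+r^2\|\E Hu\|_{L^q(B)}\lesssim r^{d/q-d/2}[u]_{AB}.
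\]
\end{lem}

\section{Connection with the free Laplacian: wave packets and the boundary layer}\label{s3}

We let $\lambda\to\infty$ along an arbitrary sequence. For later use we allow real potentials $V=V_\lambda$ with
\begin{equation}\label{adm}
|V|\le\tau_\lambda\,\lambda^2(1+\lambda\delta)^{-3},\qquad 1\ge\tau_\lambda\to0 .
\end{equation}
Put $S=(H+V-\lambda^2)/(2\lambda)$, and let $S^0=(-\Delta-\lambda^2)/(2\lambda)$ on $\R^d$. By \eqref{heat} with $t=\lambda^{-2}$,
\begin{equation}\label{diag}
\one_{S\le s}(X,X)\lesssim\lambda^d\qquad\text{for }s\le\lambda/2 .
\end{equation}

Consider a ball $B(X_0,r)$ with $X_0\in\Omega$ and $r\le\delta(X_0)/20$. For $\theta\in\Sp$, let $t(\theta)$ be the largest $t$ such that at least one of the segments $X_0\pm[0,t]\theta$ lies in $\{\delta\ge2r\}$. Note that $t(\theta)\ge\delta(X_0)-2r\ge18r$.

\begin{lem}\label{crofton}
$\displaystyle r^d\int_\Sp\frac{d\theta}{t(\theta)}\lesssim\int_{B(X_0,4r)\times\Sp}\frac{dz}{\ell(z)}$.
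\end{lem}

\begin{proof}
Suppose that $t(\theta)<s$. There are $t_\pm\in[18r,s)$ with $\delta(X_0\pm t_\pm\theta)=2r$. So there are balls $B_\pm\subset B(X_0\pm t_\pm\theta,3r)\setminus\overline\Omega$ of radius $r/C_0$. Put $L=t_++t_-$.

The lines that meet both $B_+$ and $B_-$ form a set of measure at least $cr^{d-1}(r/L)^{d-1}$. Their directions lie in the cap $\Theta$ of radius $Cr/L$ around $\theta$. By convexity each of them meets $B(X_0,3r)$, so it crosses $B(X_0,4r)\subset\Omega$ in a segment of length at least $2r$. The chord containing this segment lies between $B_-$ and $B_+$, and has length less than $3s$. Hence
\[
r^d|\Theta|\lesssim\big|\{z\in B(X_0,4r)\times\Theta:\ell(z)<3s\}\big|.
\]
By Vitali's covering lemma on $\Sp$,
\[
r^d\,|\{\theta:t(\theta)<s\}|\lesssim\big|\{z\in B(X_0,4r)\times\Sp:\ell(z)<3s\}\big|.
\]
Now integrate against $ds/s^2$.
\end{proof}

Assume also that $\lambda r\ge1$. Let $\chi\in C_c^\infty(B(X_0,r))$ be real, with $|\partial^\alpha\chi|\le C_\alpha r^{-|\alpha|}$. Let $\mu_\xi$ and $\mu^0_\xi$ be the spectral measures of $\psi=\chi e^{i\xi\cdot X}$ for $S$ and for $S^0$. Write $\mu_\xi(s)=\mu_\xi((-\infty,s])$, and likewise for $\mu_\xi^0$. By Plancherel's theorem,
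\begin{equation}\label{planch}
\begin{aligned}
(2\pi)^{-d}\int\mu_\xi(s)\,d\xi&=\tr(\chi^2\one_{S\le s}),\\
(2\pi)^{-d}\int\mu^0_\xi(s)\,d\xi&=c_0(\lambda^2+2\lambda s)^{d/2}\int\chi^2 .
\end{aligned}
\end{equation}

\begin{lem}\label{packet}
Let $\beta:\Sp\to[0,1]$ be measurable, and let $s,s+L\in[-\lambda/4,\lambda/4]$ with $L>0$. Then
\begin{align}
\int\beta(\xi/|\xi|)\,|\mu_\xi(s)-\mu^0_\xi(s)|\,d\xi
&\lesssim\lambda^{d-1}r^d\int_\Sp\frac{\beta(\theta)}{t(\theta)}\,d\theta+(\lambda r)^{d-3/2},\label{pk1}\\
\int\Big|\frac1L\int_s^{s+L}\big(\mu_\xi(s')-\mu^0_\xi(s')\big)ds'\Big|\,d\xi
&\lesssim\frac{\lambda^{d-1}r^{d-2}}{L}+(\lambda r)^{d-3/2}.\label{pk2}
\end{align}
\end{lem}

\begin{proof}
\emph{Frequencies far from $\lambda$.} If $|\xi|<\lambda/4$, then $\|(-\Delta+V-|\xi|^2)\psi\|\lesssim r^{d/2}\lambda/r$, and the same holds without $V$. By Chebyshev's inequality, both measures have mass $O(r^d(\lambda r)^{-2})$ above $s$. Their total masses agree, so these $\xi$ contribute $O((\lambda r)^{d-2})$.

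For $|\xi|>4\lambda$ we bound the two measures separately. If $(H+V)u=\kappa u$ with $\kappa\le2\lambda^2$, then
\[
(-\Delta-\kappa)(\chi u)=-2\operatorname{div}(u\nabla\chi)+(\Delta\chi-V\chi)u .
\]
Therefore $\int_{|\xi|>4\lambda}|\widehat{\chi u}|^2\lesssim(\lambda r)^{-2}\|u\|_{L^2(B(X_0,r))}^2$. Summing over eigenfunctions with \eqref{diag} gives $\int_{|\xi|>4\lambda}\mu_\xi(s)\,d\xi\lesssim(\lambda r)^{d-2}$. The same bound for $\mu_\xi^0$ follows from the decay of $\widehat\chi$.

\emph{Propagation.} Let $\xi=\rho\theta$ with $\lambda/4\le\rho\le4\lambda$, and put $t_*=\frac14\min\{t(\theta),r(\lambda r)^{1/2}\}$. Define
\[
\psi^t(X)=e^{i\xi\cdot X-it(\rho^2-\lambda^2)/2\lambda}\sum_{k=0}^2\frac1{k!}\Big(\Big(\frac{it\Delta}{2\lambda}\Big)^k\chi\Big)\Big(X-\frac{t\xi}\lambda\Big).
\]
For $|t|\le t_*$ and one of the two signs of $t$, the function $\psi^t$ is supported in $\Omega\cap\{\delta\ge r\}$. For these $t$, both $(i\partial_t-S)\psi^t$ and $(i\partial_t-S^0)\psi^t$ have norm $O(r^{d/2}\lambda(\lambda r)^{-3})$. By Duhamel's formula,
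\begin{equation}\label{four}
|\widehat{\mu_\xi}(t)-\widehat{\mu^0_\xi}(t)|\le b|t|,\qquad b=Cr^d\lambda(\lambda r)^{-3}.
\end{equation}
Changing the sign of $t$ conjugates both Fourier transforms, so \eqref{four} holds for all $|t|\le t_*$.

\emph{Smoothing.} Let $k$ be an even Schwartz function with $\int k=1$ and $\widehat k$ supported in $[-1,1]$. Put $k_*=t_*k(t_*\cdot)$ and $f=\one_{(-\infty,s]}$. Since $|\widehat f(t)|\le1/|t|$ for $t\ne0$, \eqref{four} gives
\[
\Big|\int f*k_*\,d(\mu_\xi-\mu_\xi^0)\Big|\lesssim bt_*.
\]
Also $|f-f*k_*|\lesssim h_s:=h(t_*(\cdot-s))$. Here $h$ is a fixed function comparable to $(1+s^2)^{-1}$, whose Fourier transform is bounded and supported in $[-1,1]$. Applying \eqref{four} to $h_s$ as well, we get
\[
|\mu_\xi(s)-\mu^0_\xi(s)|\lesssim\int h_s\,d\mu^0_\xi+bt_* .
\]
We have $bt_*\lesssim r^d(\lambda r)^{-3/2}$, and the integral of this over $\xi$ is $O((\lambda r)^{d-3/2})$. Next,
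\[
\int h_s\,d\mu_\xi^0=(2\pi)^{-d}\int|\widehat\chi(\eta)|^2\,h_s\Big(\frac{|\rho\theta+\eta|^2-\lambda^2}{2\lambda}\Big)d\eta .
\]
For $|\eta|\le\lambda/8$, the argument of $h_s$ has $\rho$-derivative at least $1/8$. So the integral of this part against $\rho^{d-1}d\rho$ is $O(\lambda^{d-1}r^d/t_*)$. The part $|\eta|>\lambda/8$ contributes $O((\lambda r)^{d-2})$. Integrating in $\theta$ proves \eqref{pk1}.

For \eqref{pk2}, let $f$ be the average of $\one_{(-\infty,s']}$ over $s'\in[s,s+L]$. Its second derivative consists of two point masses of size $1/L$. As $k$ is even, $|f-f*k_*|\lesssim(Lt_*)^{-1}(h_s+h_{s+L})$. Repeat the argument and use $t_*\ge r/4$.
\end{proof}

We now turn to the points within a few wavelengths of the boundary. Set
\[
g(t)=(2\pi)^{-d}\int_{|\xi|\le1}\cos(2t\xi_d)\,d\xi .
\]
Then $|g(t)|\lesssim t^{-(d+1)/2}$, and $\int_0^\infty g=c_1$ by Fourier inversion.

\begin{lem}\label{blow}
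Let $x\in\partial^*\Omega$, $y\in\Pi_x$ and $X=x+y/\lambda$. If $s=s_\lambda$ stays bounded, then
\[
\lambda^{-d}\one_{S\le s}(X,X)\to c_0+g(y\cdot\nu(x)).
\]
\end{lem}

\begin{proof}
Let $H_\lambda$ and $H_+$ be the Neumann Laplacians of $\Omega_\lambda=\lambda(\Omega-x)$ and of $\Pi_x$. Take $f\in C_c(\Pi_x)$ and $a>0$, and put $u_\lambda=(H_\lambda+a)^{-1}f$. The zero extensions of $u_\lambda$ and $\nabla u_\lambda$ are bounded in $L^2(\R^d)$. By Lemma \ref{geo}(3), their weak limits are the zero extensions of some $u\in H^1(\Pi_x)$ and of $\nabla u$. Testing the equation with $C_c^\infty(\R^d)$ shows that $u=(H_++a)^{-1}f$.

Thus the spectral measures of $f$ converge weakly, and $\langle e^{-tH_\lambda}f,f\rangle\to\langle e^{-tH_+}f,f\rangle$. The heat kernels are bounded by \eqref{heat}, hence locally equicontinuous in $\Pi_x\times\Pi_x$. So they converge pointwise. The rescaled potential tends to zero uniformly and does not change this limit.

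By the continuity theorem for Laplace transforms, the rescaled spectral functions at $(y,y)$ converge to that of $H_+$, which is continuous in the energy. By the method of images, its value at energy $1$ is $c_0+g(y\cdot\nu)$.
\end{proof}

Fix a Whitney partition $\sum_j\chi_j^2=1$ on $\Omega$, with $\chi_j$ as in Lemma \ref{packet} for the ball $B(X_j,r_j)$, $r_j=\delta(X_j)/20$. The balls $B(X_j,4r_j)$ have bounded overlap. By Lemma \ref{geo}, the number of $j$ with $r\le r_j\le2r$ is $O(r^{1-d})$. Put $\varphi_\eps=\sum_{\delta(X_j)>\eps}\chi_j^2$, and for bounded $\varphi$ define
\[
D_\varphi(s)=\lambda^{1-d}\Big(\tr(\varphi\one_{S\le s})-c_0(\lambda^2+2\lambda s)^{d/2}\int_\Omega\varphi\Big).
\]

\begin{prop}\label{layer}
There are $C$, $C_\eps$ and $\eta(\eps)$, with $\eta(\eps)\to0$ as $\eps\to0$, such that for all potentials as in \eqref{adm}, all $R,L>0$ and all $s_0\in\R$,
\begin{align}
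\limsup_\lambda\sup_{|s|\le R}|D_{1-\varphi_\eps}(s)-c_1\sigma(\bd)|&\le\eta(\eps),\label{l1}\\
\limsup_\lambda\sup_{|s|\le R}|D_{\varphi_\eps}(s)|&\le C,\label{l2}\\
\limsup_\lambda\Big|\frac1L\int_{s_0}^{s_0+L}D_{\varphi_\eps}(s)\,ds\Big|&\le\frac{C_\eps}L.\label{l3}
\end{align}
\end{prop}

\begin{proof}
If $\lambda r_j\ge1$, then \eqref{planch}, \eqref{pk1} and Lemma \ref{crofton} give
\begin{equation}\label{each}
|D_{\chi_j^2}(s)|\lesssim\int_{B(X_j,4r_j)\times\Sp}\frac{dz}\ell+r_j^{d-1}(\lambda r_j)^{-1/2}.
\end{equation}
With \eqref{santalo}, this proves \eqref{l2}. The sum defining $\varphi_\eps$ is finite, so \eqref{l3} follows from \eqref{pk2}.

Fix a large $K$ and write $1-\varphi_\eps=\varphi^0+\varphi^1$, where $\varphi^0$ collects the indices with $r_j<K/\lambda$. By \eqref{each},
\[
|D_{\varphi^1}(s)|\le\eta(\eps)+CK^{-1/2},\qquad\eta(\eps):=C\int_{\{z\in\X:\ \delta\le2\eps\}}\frac{dz}\ell .
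\]
By \eqref{santalo}, $\eta(\eps)\to0$.

The function $\varphi^0$ equals $1$ where $\lambda\delta\le K$, and vanishes where $\lambda\delta>21K$. Let $k\ge0$ be continuous and compactly supported, with $k=1$ on $B(0,42K)$. If $F$ is supported in $\Omega\cap\{\lambda\delta\le21K\}$, Fubini's theorem gives
\[
\lambda\int F=\int_{\bd}\int_{\R^d}\frac{F(x+y/\lambda)\,k(y)}{\lambda^{d-1}\int k(y+\lambda(x-x'))\,d\sigma(x')}\,dy\,d\sigma(x).
\]
By Lemma \ref{geo}, the denominator is bounded below on the support of the numerator. For $x\in\partial^*\Omega$ it tends to the integral of $k$ over the plane $y+\partial\Pi_x$. Suppose that $F=F_\lambda$ is uniformly bounded, and that $F(x+y/\lambda)\to f(y\cdot\nu(x))$ for almost all $x\in\bd$ and $y\in\Pi_x$. Dominated convergence then gives $\lambda\int F\to\sigma(\bd)\int_0^\infty f$.

Now $D_{\varphi^0}(s)=\lambda\int\varphi^0e$, where $e(X)=\lambda^{-d}\one_{S\le s}(X,X)-c_0(1+2s/\lambda)^{d/2}$. Apply the preceding remark to $e\one_{\lambda\delta\le K}$ and to $|e|\one_{K<\lambda\delta\le21K}$, using \eqref{diag} and Lemma \ref{blow}. For any bounded $s=s_\lambda$ we obtain
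\[
\limsup_\lambda|D_{\varphi^0}(s)-c_1\sigma(\bd)|\le2\sigma(\bd)\int_K^\infty|g| .
\]
Letting $K\to\infty$ proves \eqref{l1}.
\end{proof}

\section{Estimates for functions in a spectral window}\label{s4}

From now on $S=(H-\lambda^2)/(2\lambda)$, with no potential. Let $P_R=\one_{[-R,R]}(S)$, with range $E_R$. Proposition \ref{layer} shows that, for bounded intervals $I$ and fixed $R$,
\begin{gather}
\limsup_\lambda\lambda^{1-d}\tr\one_I(S)\le C(1+|I|),\label{count}\\
\lim_{\eps\to0}\limsup_\lambda\lambda^{1-d}\tr(\one_{\delta<\eps}P_R)=0 .\label{tight}
\end{gather}

\subsection{The mass in the boundary layer}

The law of reflection requires much more than \eqref{tight}. We need the mass within one wavelength of $\bd$ to be $O(1/\lambda)$. This holds once a small subspace is discarded. Let $w=\lambda(1+\lambda\delta)^{-3}$.

\begin{lem}[Key lemma]\label{key}
For all $R\ge1$ and $\eps>0$ there is $M$ with the following property. For all large $\lambda$, the space $E_R$ has a subspace of codimension at most $\eps\lambda^{d-1}$ on which
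\[
\int_\Omega w|u|^2\le M\|u\|^2 .
\]
\end{lem}

\begin{proof}
If not, there are $\lambda=\lambda_n\to\infty$ such that $P_RwP_R$ has more than $\eps\lambda^{d-1}$ eigenvalues greater than $n$. The same is then true of $w^{1/2}P_Rw^{1/2}$. Put $\tau=n^{-1/2}$. The operators $S\pm\tau w$ correspond to potentials that satisfy \eqref{adm} for large $n$. Consider
\[
\Xi(s)=\tr\one_{S-\tau w\le s}-\tr\one_{S+\tau w\le s}\ge0 .
\]
By \eqref{l1} and \eqref{l3}, there is $L\ge R$ such that, for each $s_0$, the mean of $\Xi$ over $[s_0,s_0+L]$ is at most $\eps\lambda^{d-1}/4$ for large $n$.

Let $\Gamma(s)=\tr\one_{[s,s+\gamma]}(S)$. By \eqref{count}, we can fix $\gamma\in(0,1)$ so that the mean of $\Gamma$ over $[0,L]$ is at most $\eps\lambda^{d-1}/4$ for large $n$. So there is $s\in[0,L]$, with neither $s$ nor $s+\gamma$ an eigenvalue of $S$, such that
\begin{equation}\label{pigeon}
\Xi(s)+\Xi(s+\gamma)+\Gamma(s)<\eps\lambda^{d-1}.
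\end{equation}

The operator $K(s)=w^{1/2}(S-s)^{-1}w^{1/2}$ is compact and self-adjoint. The eigenvalues of $S-tw$ decrease strictly in $t$. They equal $s$ exactly when $1/t$ is an eigenvalue of $K(s)$, and the multiplicities agree. This is the Birman--Schwinger principle. It shows that $K(s)$ has at most $\Xi(s)$ eigenvalues of modulus greater than $1/\tau$. The same holds at $s+\gamma$. Now
\[
K(s+\gamma)-K(s)=w^{1/2}f(S)w^{1/2},\qquad f(t)=\frac{\gamma}{(t-s)(t-s-\gamma)}.
\]
Outside $[s,s+\gamma]$ we have $f\ge\gamma(2L+1)^{-2}\one_{[-R,R]}$. Hence
\[
\gamma(2L+1)^{-2}\,w^{1/2}P_Rw^{1/2}\le K(s+\gamma)-K(s)+K',
\]
where $K'$ has rank at most $\Gamma(s)$. By \eqref{pigeon} and the min-max principle, $w^{1/2}P_Rw^{1/2}$ has fewer than $\eps\lambda^{d-1}$ eigenvalues greater than $2(2L+1)^2\gamma^{-1}n^{1/2}$. For large $n$ this is a contradiction.
\end{proof}

\subsection{Phase space densities}

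Fix a sequence $\lambda\to\infty$. To avoid repeated extractions, we take limits along a free ultrafilter and denote them by $\Lim$. Put $\Tr Y=\Lim\lambda^{1-d}\tr Y$.

For $a\in C_c^\infty(\Omega\times\R^d)$, let $\Op(a)u=a(X,D/\lambda)(\zeta u)$, where $\zeta\in C_c^\infty(\Omega)$ equals $1$ near the spatial support of $a$. We use the interior semiclassical calculus \cite[Chapters 4 and 5]{Zw}. In particular,
\begin{equation}\label{comm}
i[S,\Op(a)]=\Op(\xi\cdot\nabla_Xa)+O(1/\lambda)\qquad\text{on }E_R .
\end{equation}

Let $\Y$ be the set of uniformly bounded families of operators $Y=Y_\lambda$ such that $Y=P_RYP_R$ for some $R$. Write $\|Y\|$ for the uniform bound. If $Y\in\Y$, then $\dot Y:=i[S,Y]$ also belongs to $\Y$.

For $Y\ge0$, the sharp G\aa rding inequality shows that $a\mapsto\Tr(\Op(a)Y)$ is a positive measure $W_Y$, of mass at most $\Tr Y$. On $E_R$ we have $-\lambda^{-2}\Delta u=u+O(\|u\|/\lambda)$. So $W_Y$ lives on $\X$, and the formula extends to the symbols of local translations and of first order differential operators. For general $Y\in\Y$, we define $W_Y$ by linearity. Splitting $Y$ into four positive operators gives
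\begin{equation}\label{dom}
|W_Y|\le2\|Y\|\,W_{P_R},\qquad|W_Y|(\X)\le2\Tr|Y| .
\end{equation}

\begin{lem}\label{dens}
Each $W_Y$ is a function in $L^1(\X)$. For every bounded interval $I$,
\begin{equation}\label{mean}
\big|W_{\one_I(S)}(X,\xi)-(2\pi)^{-d}|I|\big|\le C/\delta(X)\qquad\text{a.e.}
\end{equation}
Moreover $\xi\cdot\nabla_XW_Y=W_{\dot Y}$ in the sense of distributions.
\end{lem}

\begin{proof}
Let $\chi$ be a fixed bump function rescaled to $B(X_0,r)$, and let $\beta:\Sp\to[0,1]$ be smooth. Then
\[
\int\chi^2\beta\,dW_{\one_I(S)}=\Lim\lambda^{1-d}(2\pi)^{-d}\int\beta(\xi/|\xi|)\,\mu_\xi(I)\,d\xi .
\]
With $\mu_\xi^0$ in place of $\mu_\xi$, the limit is $(2\pi)^{-d}|I|\int\chi^2\int\beta$. By \eqref{pk1} and $t(\theta)\ge\delta(X_0)/2$, the two limits differ by at most $Cr^d\delta(X_0)^{-1}\int\beta$. Since $X_0$, $r$ and $\beta$ are arbitrary, differentiation gives \eqref{mean}. The first assertion follows from \eqref{dom}, and the last from \eqref{comm} and cyclicity of the trace.
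\end{proof}

In particular $W_{P_R}$ is constant along almost every chord. By \eqref{dom}, $W_Y$ is Lipschitz along almost every chord. So it has boundary values $W_Y(x,\xi)$ for almost every $(x,\xi)\in\bd\times\Sp$.

\subsection{The law of reflection}

\begin{prop}\label{reflect}
For $Y\in\Y$ and almost every $(x,\xi)\in\bd\times\Sp$,
\[
W_Y(x,\xi)=W_Y\big(x,\xi-2(\xi\cdot\nu)\nu\big).
\]
\end{prop}

For smooth $a$ on $\R^d\times\Sp$, define the boundary flux
\[
\F_Y(a)=\int_\X\big((\xi\cdot\nabla_Xa)W_Y+aW_{\dot Y}\big)\,dz .
\]
We first estimate it for operators that live on a suitable subspace of $E_R$.

Fix $R\ge1$ and $\eps>0$, and let $M$ be given by Lemma \ref{key}. Let $Z\ge1$ and $\vartheta\in(0,1)$ be parameters. By the theorems of Lusin and Egorov, there are compact sets $G\subset\partial^*\Omega$, with $\sigma(\bd\setminus G)$ as small as we like, on which $\nu$ is continuous and the convergence in Lemma \ref{geo}(1) is uniform.

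Given $\kappa\ge4$, put $r=\kappa/\lambda$. Let $B_i$ be the balls of radius $r$ centered at the points of a maximal $r/2$-separated subset of $\bd$. For $\kappa=4Z$, call $B_i$ \emph{bad} if it does not meet $G$. By Lemma \ref{geo}, there are at most $Cr^{1-d}\sigma(\bd\setminus G)$ bad balls.

Let $\wt E$ consist of the $u$ in the subspace of Lemma \ref{key} such that $\E u$ has mean zero on each cube of the grid $(\vartheta/\lambda)\mathbb Z^d$ that meets $2AB_i$ for some bad $B_i$. This imposes at most $C_{Z,\vartheta}\,\sigma(\bd\setminus G)\lambda^{d-1}$ conditions. We choose $G$, depending on $\eps$, $Z$ and $\vartheta$, so that
\begin{equation}\label{codim}
\sigma(\bd\setminus G)\le\eps,\qquad\dim E_R-\dim\wt E\le2\eps\lambda^{d-1}.
\end{equation}

Let $\wt P$ be the orthogonal projection onto $\wt E$. Let $\m$ be the weak limit of the measures $\lambda^{1-d}w(X)\wt P(X,X)\,dX$. It is carried by $\bd$, and its mass is at most $C_RM$.

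\begin{lem}\label{flux}
Suppose that $Y=\wt PY\wt P$ and $\|Y\|\le1$. For $\chi\in C_c^\infty(\R^d)$ and $y\in\R^d$,
\begin{equation}\label{f1}
|\F_Y(\chi e^{iy\cdot\xi})|\lesssim(1+|y|)^{11}\int|\chi|\,d\m .
\end{equation}
Suppose in addition that $x_0\in G$, $y\perp\nu(x_0)$, $|y|\le Z$, and $\chi=0$ on $\bd\setminus B(x_0,\rho)$. Then, as $\rho\to0$,
\begin{equation}\label{f2}
|\F_Y(\chi e^{iy\cdot\xi})|\le C_Z\big(\vartheta^2+o(1)\big)\int|\chi|\,d\m .
\end{equation}
\end{lem}

\begin{proof}
We may take $\chi$ real. Write $Ju=(\E u)(\cdot+y/\lambda)$ and $\Omega'=\Omega-y/\lambda$. For $u,v\in E_R$, the two Neumann conditions give
\[
\int_\Omega\chi\,Ju\,\overline{Hv}=\int_\Omega\nabla(\chi Ju)\cdot\nabla\bar v,\qquad
\int_{\Omega'}JHu\,\chi\,\overline{\E v}=\int_{\Omega'}\nabla Ju\cdot\nabla(\chi\overline{\E v}).
\]
Replace $\Omega'$ by $\Omega$ in the second identity and subtract it from the first. Since $H=\lambda^2+2\lambda S$, we find
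\begin{equation}\label{ident}
2\lambda\big(\langle\chi Ju,Sv\rangle-\langle\chi JSu,v\rangle\big)
=\int_\Omega\nabla\chi\cdot(Ju\,\nabla\bar v-\bar v\,\nabla Ju)+\Err(u,v),
\end{equation}
where
\[
|\Err(u,v)|\le\int_{\Omega\triangle\Omega'}\big(|\nabla Ju||\nabla(\chi\E v)|+|\chi||JHu||\E v|\big).
\]

Write $Y=\sum_ns_n\langle\cdot,v_n\rangle u_n$, with $0\le s_n\le1$ and orthonormal families $u_n,v_n$ in $\wt E$. Apply \eqref{ident} to $(u_n,v_n)$, multiply by $-is_n\lambda^{-d}/2$, and sum. The left side becomes $\lambda^{1-d}\tr(\chi J\dot Y)$.

Away from $\bd$, the operator $J$ has symbol $e^{iy\cdot\xi}$. The part of the main terms that comes from $\{\delta<\eps'\}$ tends to zero with $\eps'$. This follows from \eqref{tight}, \eqref{jones} and the inequality
\[
\|\zeta\nabla u\|^2\lesssim\|\zeta Hu\|\,\|\zeta u\|+\|u\nabla\zeta\|^2,
\]
which is valid for every real Lipschitz function $\zeta$. So the left side tends to $\int\chi e^{iy\cdot\xi}W_{\dot Y}$, and the first term on the right tends to $-\int(\xi\cdot\nabla\chi)e^{iy\cdot\xi}W_Y$. Hence
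\begin{equation}\label{ferr}
|\F_Y(\chi e^{iy\cdot\xi})|\le\Lim\lambda^{-d}\sum_n|\Err(u_n,v_n)| .
\end{equation}

If $\kappa\ge4\max(1,|y|)$, the balls $B_i$ cover $\Omega\triangle\Omega'$. Put $e_i=(|B_i\cap(\Omega\triangle\Omega')|/|B_i|)^{1-2/q}$. H\"older's inequality and Lemma \ref{meyers} give
\begin{equation}\label{cells}
|\Err(u,v)|\lesssim\lambda^2\sum_i\Big(e_i\sup_{B_i}|\chi|+r\|\nabla\chi\|_\infty\Big)\big([u]_{2AB_i}^2+[v]_{2AB_i}^2\big).
\end{equation}
For any fixed dilate $B$ of $B_i$,
\[
\lambda[u]_B^2\lesssim\kappa^{11}\int_{B\cap\Omega}w|u|^2+\kappa^8\lambda\int_{B\cap\Omega}|u^\sharp|^2,
\]
where $u^\sharp=|\lambda^{-2}Hu-u|+|\lambda^{-4}H^2u-u|$. On $E_R$ we have $\|u^\sharp\|\le C_R\|u\|/\lambda$. By \eqref{count} and bounded overlap, $u^\sharp$ contributes nothing to the limit in \eqref{ferr}. Neither does the term $r\|\nabla\chi\|_\infty$. Taking $\kappa=4(1+|y|)$ and using $e_i\le1$, we obtain \eqref{f1}.

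For \eqref{f2}, take $\kappa=4Z$. Balls not contained in $B(x_0,2\rho)$ contribute nothing to the limit. If $B_i\subset B(x_0,2\rho)$ contains a point $x\in G$, then $\Omega$ is close in measure to $x+\Pi_x$ in $2B_i$, uniformly as $\lambda\to\infty$. Since $y\perp\nu(x_0)$,
\[
e_i\lesssim|\nu(x)-\nu(x_0)|^{1-2/q}+o_{\lambda\to\infty}(1).
\]
This is small with $\rho$, because $\nu$ is continuous on $G$. If $B_i$ is bad and $u\in\wt E$, Poincar\'e's inequality on the cubes of the grid and Lemma \ref{meyers} give
\[
\|u\|_{L^2(2AB_i\cap\Omega)}\lesssim\frac\vartheta\lambda\|\nabla\E u\|_{L^2(CB_i)}\lesssim\vartheta\,[u]_{CAB_i}.
\]
So the bad balls gain a factor $\vartheta^2$ in \eqref{cells}, up to the negligible terms in $u^\sharp$. This proves \eqref{f2}.
\end{proof}

Extend $a(X,\cdot)$ linearly from $\Sp$ to a smooth periodic function of $\xi$, and expand it in a Fourier series. Then \eqref{f1} gives, for all smooth compactly supported $a$,
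\begin{equation}\label{f3}
|\F_Y(a)|\lesssim\int\|a(x,\cdot)\|_{C^{d+12}(\Sp)}\,d\m(x).
\end{equation}

\begin{proof}[Proof of Proposition \ref{reflect}]
Let $Y=P_RYP_R$ with $\|Y\|\le1$. Let $b$ be smooth, with compact support in the open unit ball of $\R^d$. Set
\[
\beta_x(\xi)=b\big(\xi-(\xi\cdot\nu(x))\nu(x)\big),\qquad
I_Y(x)=\int_\Sp\beta_x(\xi)\,W_Y(x,\xi)\,(\xi\cdot\nu(x))\,d\xi .
\]
There is $\alpha>0$ such that $|\xi\cdot\nu|\ge\alpha$ on the support of $\beta_x$. Reflection preserves $\beta_x$ and changes the sign of $\xi\cdot\nu$. So it suffices to show that $I_Y=0$ almost everywhere, for each $b$ in a countable dense family.

Let $A_t$ be the set of $x\in\partial^*\Omega$ such that $x+X\in\Omega$ whenever $0<|X|\le t$ and $X\cdot\nu(x)\ge\alpha|X|$. By Lemma \ref{geo}, these sets exhaust $\partial^*\Omega$ as $t\to0$. On a chord of length at least $t$, the boundary values of $W_Y$ are at most $t^{-1}\int|W_Y|+\int|W_{\dot Y}|$. So \eqref{santalo} and \eqref{dom} give
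\begin{equation}\label{cont}
\int_{A_t}|I_Y|\,d\sigma\le C_{b,t,R}\Tr|Y| .
\end{equation}
Put $\wt Y=\wt PY\wt P$. By \eqref{codim}, $\Tr|Y-\wt Y|\le4\eps$. We compute $I_{\wt Y}$ by differentiating the flux.

\emph{Step 1: test functions that are constant along rays.} Fix $x_0\in G$, take it as the origin, and write $\nu=\nu(x_0)$ and $\beta=\beta_{x_0}$. For almost every such point:
\begin{itemize}
\item $W_{P_R}$ has mass $o(\rho^{d-1})$ over $B(0,\rho)$;
\item $\m(B(0,\rho))/(\omega_{d-1}\rho^{d-1})$ tends to $\frac{d\m}{d\sigma}(x_0)$;
\item for almost every $\xi$, the functions $W_{\wt Y}(\cdot,\xi)$ and $\xi\cdot\nabla W_{\wt Y}(\cdot,\xi)$ have Lebesgue points almost everywhere on the chord parallel to $\xi$ that ends at $x_0$, and they are related along it by differentiation.
\end{itemize}
The first two statements follow by differentiating with respect to $\sigma$, and the third follows from \eqref{santalo}.

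Choose $t_0$ so that $|X\cdot\nu|\le\alpha|X|/4$ on $\bd\cap B(0,t_0)$. Let $\chi$ be a bump function in the unit ball of $\nu^\perp$, with integral $1$. Let $\zeta\in C_c^\infty((-\alpha t_0/4,\alpha t_0/4))$ equal $1$ near $0$. For small $\rho$, set
\[
a_\rho(X,\xi)=\beta(\xi)\,\chi\Big(\frac1\rho\Big(X-\frac{X\cdot\nu}{\xi\cdot\nu}\,\xi\Big)\Big)\,\zeta(X\cdot\nu).
\]
The operator $\xi\cdot\nabla_X$ annihilates the factor containing $\chi$. On the support of $a_\rho$ we have $|X|\le\rho+|X\cdot\nu|/\alpha$.

The region $|X|\le2\rho$ contributes $o(\rho^{d-1})$ to $\F_{\wt Y}(a_\rho)$, by \eqref{dom} and the first statement above. On the rest of the support, $|X\cdot\nu|\ge\alpha|X|/2$, and $X\in\Omega$ exactly when $X\cdot\nu>0$. The chords through these points reach a distance $ct_0$ from $\bd$. As $W_{P_R}$ is constant along chords, \eqref{mean} shows that it is bounded there, uniformly in $\rho$.

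Write $X=X'+s\xi$ with $X'\in\nu^\perp$, so that $dX=|\xi\cdot\nu|\,dX'ds$. An additional average in $s$ over intervals of length $\rho$ changes the normalized integral by $o(1)$, and produces averages over $d$-dimensional cylinders. By the third statement and dominated convergence,
\begin{equation}\label{diff}
\begin{aligned}
\lim_{\rho\to0}\rho^{1-d}\F_{\wt Y}(a_\rho)
&=\int_\Sp\beta\,|\xi\cdot\nu|\int_{s\xi\cdot\nu>0}\partial_s\big(\zeta(s\xi\cdot\nu)W_{\wt Y}(s\xi,\xi)\big)\,ds\,d\xi\\
&=-I_{\wt Y}(x_0).
\end{aligned}
\end{equation}

\emph{Step 2: the flux is small.} Put $\chi_\rho(X)=\chi((X-(X\cdot\nu)\nu)/\rho)\,\zeta(X\cdot\nu)$. On $\bd$, both $a_\rho$ and $\chi_\rho$ vanish outside $B(0,2\rho)$. On $\bd\cap B(0,2\rho)$ we have $X\cdot\nu=o(\rho)$. So $a_\rho-\chi_\rho\beta\to0$ in $C^{d+12}(\Sp)$, uniformly on $\bd$. By \eqref{f3}, $\F_{\wt Y}(a_\rho-\chi_\rho\beta)=o(\rho^{d-1})$.

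Expand $b(\eta)=\sum_{k\in\pi\mathbb Z^d}b_ke^{ik\cdot\eta}$ on $[-1,1]^d$. Then $\beta(\xi)=\sum b_ke^{iy_k\cdot\xi}$, where $y_k=k-(k\cdot\nu)\nu$ is orthogonal to $\nu$ and $|y_k|\le|k|$. Use \eqref{f2} for $|k|\le Z$ and \eqref{f1} for $|k|>Z$. Together with \eqref{diff}, this gives
\[
|I_{\wt Y}(x_0)|\le C_b\Big(C_Z\vartheta^2+\sum_{|k|>Z}|b_k||k|^{11}\Big)\frac{d\m}{d\sigma}(x_0)
\qquad\text{for a.e. }x_0\in G .
\]

\emph{Step 3: choice of the parameters.} The mass of $\m$ is at most $C_RM$, and $M$ does not depend on $Z$, $\vartheta$ or $G$. So we can choose $Z$, and then $\vartheta$, to make $\int_G|I_{\wt Y}|\,d\sigma\le\eps$. Applying \eqref{cont} to $Y-\wt Y$, we get
\[
\int_{A_t\cap G}|I_Y|\,d\sigma\le C_{b,t,R}\,\eps,\qquad\sigma(\bd\setminus G)\le\eps .
\]
As $\eps$ is arbitrary, $I_Y=0$ almost everywhere on each $A_t$.
\end{proof}

\begin{cor}\label{egorov}
For $Y\in\Y$ and $t\in\R$, we have $W_{e^{itS}Ye^{-itS}}=W_Y\circ\Phi_t$.
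\end{cor}

\begin{proof}
By Lemma \ref{dens} and Proposition \ref{reflect}, $W_Y$ is locally absolutely continuous along almost every billiard orbit, with derivative $W_{\dot Y}$. So $t\mapsto W_Y\circ\Phi_t$ is differentiable in $L^1$, with derivative $W_{\dot Y}\circ\Phi_t$. Let $Y(t)=e^{itS}Ye^{-itS}$. Since $S$ is bounded on $E_R$, \eqref{dom} shows that $t\mapsto W_{Y(t)}$ is differentiable in $L^1$, with derivative $W_{\dot Y(t)}$. Hence $W_{Y(t)}\circ\Phi_{-t}$ is constant in $t$.
\end{proof}

\section{Passage to the counting function}\label{s5}

\subsection{The contribution of periodic orbits}

The map $f\mapsto W_{f(S)}$ is positive on $C_c(\R)$. By disintegration, there are positive measures $\mathcal M_z$ on $\R$ such that $W_{f(S)}(z)=\mathcal M_z[f]:=\int f\,d\mathcal M_z$. Let $F_z$ be the right-continuous primitive of $\mathcal M_z-(2\pi)^{-d}ds$ with $F_z(0)=0$. By \eqref{mean} and \eqref{count},
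\begin{equation}\label{Mb}
\sup_s|F_z(s)|\le\frac C{\delta(X)},\qquad
\sup_k\int_\X\mathcal M_z([k,k+1])\,dz\le C .
\end{equation}

\begin{lem}\label{spec}
For almost every $z$, the function $F_z$ is constant if $T(z)=\infty$, and has period $2\pi/T(z)$ otherwise.
\end{lem}

\begin{proof}
Let $a,b\in C_c^\infty(\Omega\times\R^d)$ and $f,h\in C_c^\infty(\R)$. By \eqref{comm}, $S\Op(b)h(S)$ is uniformly bounded. So $(1-P_R)\Op(b)h(S)$ has norm $O(1/R)$, and its rank is $O(\lambda^{d-1})$ uniformly in $R$. By \eqref{dom} and the symbolic calculus, the densities of $P_R\Op(b)h(S)\in\Y$ converge in $L^1$ to $b\,\mathcal M_z[h]$ as $R\to\infty$.

Apply Corollary \ref{egorov} to these operators, with $e^{it\cdot}h$ in place of $h$. The same corollary shows that $\mathcal M_z[e^{it\cdot}h]$ is invariant under the flow. We obtain
\[
\Tr\big(\Op(a)e^{itS}\Op(b)h(S)\big)=\int_\X a\,(b\circ\Phi_t)\,\mathcal M_z[e^{it\cdot}h]\,dz .
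\]
Before the limit is taken, the left side is bounded and Lipschitz in $t$, uniformly in $\lambda$. So we may integrate against $\check f$, where $f(s)=\int\check f(t)e^{its}dt$. This shows that $\Tr(\Op(a)f(S)\Op(b)h(S))$ equals
\[
\mathcal K(a,b;f,h):=\int_\R\int_\X\check f(t)\,a\,(b\circ\Phi_t)\,\mathcal M_z[e^{it\cdot}h]\,dz\,dt .
\]
By cyclicity of the trace, $\mathcal K(a,b;f,h)=\mathcal K(b,a;h,f)$. By \eqref{Mb} and dominated convergence, this identity extends to bounded measurable $a,b$ and Schwartz functions $f,h$.

Let $I$ be a compact interval, and let $U\subset\X$ be a measurable set such that $\Phi_tz\notin U$ for $z\in U$ and $t\in I$. If $\check f$ is supported in $I$, then $\mathcal K(\one_U,\one_U;f,h)=0$. Hence $\mathcal K(\one_U,\one_U;h,f)=0$. Letting $\check h$ run through an approximate identity, we get $\int_U\mathcal M_z[f]\,dz=0$. The same applies to subsets of $U$, so $\mathcal M_z[f]=0$ almost everywhere on $U$.

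If $\Phi_tz\ne z$ for all $t\in I$, then $z$ is at positive distance from $\Phi_Iz$, because taking the closure adds only points over $\bd$. Almost all such $z$ are therefore covered by countably many sets $U$: intersect $\{z:\dist(z,\Phi_Iz)>1/n\}$ with balls of diameter less than $1/n$.

Let $I$ and $f$ run through countable dense families. We find that, for almost every $z$, the Fourier transform of $\mathcal M_z$ is supported in $T(z)\mathbb Z$, where $\infty\mathbb Z$ means $\{0\}$. The same is then true of $F_z$. A bounded function whose spectrum lies in $\{0\}$ is constant, and one whose spectrum lies in $T\mathbb Z$ has period $2\pi/T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\overline F_z$ be the mean value of $F_z$. If $T(z)<\infty$, the positive measure $\mathcal M_z$ has mass $(2\pi)^{-d}\,2\pi/T(z)$ on each period. Average $F_z(s')-F_z(s)$ over one period starting at $s$. This gives
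\[
|F_z(s)-\overline F_z|\le(2\pi)^{-d}\frac{\pi}{T(z)} .
\]
The inequality also holds when $T(z)=\infty$.

Fix $\eps$ and put $D(s)=\Lim D_{\varphi_\eps}(s)$. The function $D(s)+Cs$ is nondecreasing, and this monotonicity lets us exchange $\Lim$ with integration in $s$. Since $dc_0=(2\pi)^{-d}|\Sp|$, for almost all $s$ and $s'$ we have
\[
D(s)-D(s')=\int_\X\varphi_\eps\,\big(F_z(s)-F_z(s')\big)\,dz .
\]
Average over $s'\in[0,L]$ and let $L\to\infty$, using \eqref{l3} and \eqref{Mb}. With \eqref{period}, we obtain
\[
|D(s)|=\Big|\int_\X\varphi_\eps\,(F_z(s)-\overline F_z)\,dz\Big|\le\frac{(2\pi)^{1-d}}2\int_\Sigma\frac{d\varsigma}p
\]
for almost every $s$. By monotonicity, the bound also holds at $s=0$. Finally,
\[
\lambda^{1-d}\big(N(\lambda)-c_0|\Omega|\lambda^d\big)=D_{1-\varphi_\eps}(0)+D_{\varphi_\eps}(0).
\]
Use \eqref{l1} and let $\eps\to0$. Since the sequence of $\lambda$ was arbitrary, the theorem follows.
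\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first assertion holds because $2/3<1$. For the second, $\nu$ agrees almost everywhere with the normal of one of the hyperplanes. Fix a finite sequence of hyperplanes, and let $X\mapsto OX+v$ be the composition of the reflections in them. Unfolding a periodic orbit that follows this sequence gives $O\xi=\xi$, and if $O$ is the identity, $v=T\xi\ne0$. In either case $\xi$ lies in a fixed null set. There are only countably many such sequences, so $p=\infty$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} when $\sigma(\bd)<\infty$]
Part (2) and the remainder bound in part (1) are contained in Theorem \ref{main2}. For part (3), let $Q(\lambda)=\lambda^{1-d}(N(\lambda)-c_0|\Omega|\lambda^d)$, which is bounded for $\lambda\ge1$. By \eqref{l1} and \eqref{l3},
\[
\lim_{L\to\infty}\limsup_{\lambda\to\infty}\Big|\frac1L\int_\lambda^{\lambda+L}Q-c_1\sigma(\bd)\Big|=0 .
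\]
It follows that, as $t\to0$,
\begin{equation}\label{laplace}
\tr e^{-tH}-(4\pi t)^{-d/2}|\Omega|=\int_0^\infty2t\lambda^de^{-t\lambda^2}Q(\lambda)\,d\lambda
\end{equation}
is asymptotic to $c_1\sigma(\bd)\,\Gamma(\frac{d+1}2)\,t^{(1-d)/2}=\frac14\sigma(\bd)(4\pi t)^{(1-d)/2}$.
\end{proof}

\subsection{Boundaries of infinite area}\label{s52}

We now drop the assumption that $\sigma(\bd)$ is finite. Let $t=r^2$ be small. Take a maximal family of disjoint balls $B(x_i,r)$ centered on $\bd$, and let $n_r$ be their number. We claim that
\begin{equation}\label{lower}
\tr e^{-tH}-(4\pi t)^{-d/2}|\Omega|\gtrsim n_r .
\end{equation}
The doubled balls cover $\bd$, so $\sigma(\bd)\lesssim\liminf_{r\to0}n_rr^{d-1}$. If $\sigma(\bd)=\infty$, the claim therefore gives part (3) of Theorem \ref{main}. By \eqref{laplace}, $Q$ is then unbounded at infinity, which completes part (1).

To prove the claim, let $e_\xi=e^{i\xi\cdot X}\in H^1(\Omega)$. Its spectral measure for $H$ has mass $|\Omega|$ and first moment $|\xi|^2|\Omega|$. By Plancherel's theorem, the left side of \eqref{lower} equals $(2\pi)^{-d}\int\Lambda(\xi)\,d\xi$, where
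\[
\Lambda(\xi)=\langle e^{-tH}e_\xi,e_\xi\rangle-e^{-t|\xi|^2}|\Omega| .
\]
By Jensen's inequality $\Lambda\ge0$; this is Kr\"oger's argument \cite{Kr}. If $a=t|\xi|^2\in[1/4,1]$, then
\[
e^{-s}-e^{-a}+e^{-a}(s-a)\gtrsim\frac{(s-a)^2}{1+s}\qquad\text{for }s\ge0 .
\]
By the spectral theorem and the Cauchy--Schwarz inequality, every nonzero $v\in H^1(\Omega)$ satisfies
\[
\Lambda(\xi)\gtrsim\frac{t^2\big|\int_\Omega(\nabla e_\xi\cdot\nabla\bar v-|\xi|^2e_\xi\bar v)\big|^2}{\int_\Omega(|v|^2+t|\nabla v|^2)} .
\]
Take $v=e_\xi f$ with $f\in C_c^\infty(\R^d)$ real, and put $\theta=\xi/|\xi|$. This gives
\begin{equation}\label{gap}
\Lambda(\xi)\gtrsim\frac{t\,\big|\int_\Omega\theta\cdot\nabla f\big|^2}{\int(f^2+t|\nabla f|^2)} .
\end{equation}

For each $i$, there is a set of directions $\theta$, of measure at least $c$, for which the corkscrew balls of $B(x_i,r)$ contain aligned balls $B(X^+,cr)\subset\Omega$ and $B(X^-,cr)\subset\R^d\setminus\overline\Omega$, with $X^+=X^-+L\theta$ and $0<L\le2r$. Let $k$ be a bump function of height $1$ on $B(0,cr)$, and set
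\[
f_i(X)=\frac1r\int_0^Lk(X-X^--s\theta)\,ds .
\]
This function is supported in $B(x_i,r)$, and $|f_i|+r|\nabla f_i|\lesssim1$. Moreover,
\[
-\int_\Omega\theta\cdot\nabla f_i=\frac1r\int k\approx r^{d-1}.
\]
Let $n(\theta)$ be the number of indices $i$ for which $\theta$ is admissible, and let $f$ be the sum of the corresponding $f_i$. Then \eqref{gap} gives $\Lambda(\xi)\gtrsim n(\theta)r^d$. Since $\int_\Sp n(\theta)\,d\theta\gtrsim n_r$, integrating over $1/2\le r|\xi|\le1$ proves \eqref{lower}.

\subsection{Proof of the local regularity estimate}\label{s53}

\begin{proof}[Proof of Lemma \ref{meyers}]
Extend $\nabla u$ and $Hu$ by zero outside $\Omega$. Let $B$ be any small ball, of radius $r$. The Neumann condition lets us test the equation with $\zeta^2(u-c)$, where $\zeta$ is a cutoff for $B$ and $c$ is any constant. This gives
\begin{equation}\label{cacc}
\int_B|\nabla u|^2\lesssim r^{-2}\int_{2B\cap\Omega}|u-c|^2+r^2\int_{2B}|Hu|^2 .
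\end{equation}
Fix $q_0\in(\frac{2d}{d+2},2)$. Apply the Sobolev--Poincar\'e inequality on $2B$, to $u$ if $2B\subset\Omega$ and to $\E u$ if $2B$ meets $\bd$. By \eqref{jones},
\[
\frac1{|B|}\int_B|\nabla u|^2\lesssim\Big(\frac1{|B|}\int_{CB}|\nabla u|^{q_0}\Big)^{2/q_0}+\frac{r^2}{|B|}\int_{CB}|Hu|^2 .
\]
Gehring's lemma \cite[Chapter V, Proposition 1.1]{Gi} now provides $q>2$ such that
\[
\|\nabla u\|_{L^q(B)}\lesssim r^{d/q-d/2}\|\nabla u\|_{L^2(CB)}+r\|Hu\|_{L^q(CB)} .
\]
We take $q$ so close to $2$ that $H^1$ embeds locally in $L^q$. Apply this embedding to $\E u$ and $\E Hu$, and use \eqref{jones}. Then apply \eqref{cacc} with $c=0$ to $u$ and to $Hu$. Each of the three norms in the lemma is thereby bounded by $Cr^{d/q-d/2}[u]_{AB}$, once $A$ is large enough.
\end{proof}

\end{document}
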